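\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Osh}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\title{Mod $p$ cohomology of uniruled and rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

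\begin{document}

\begin{abstract}
We prove that Frobenius is nilpotent on $H^n(X,\Osh_X)$ for every smooth projective uniruled variety $X$ of dimension $n$ in characteristic $p>0$, whether or not the uniruling is separable. It follows that smooth projective rationally chain connected threefolds have no higher \'etale cohomology with coefficients in $\ZZ/p^m\ZZ$ or $\ZZ_p$.

We also show that a projective morphism between smooth varieties of any dimension has no higher direct images mod $p^m$ if its generic fibre is rationally connected of dimension at most three. The generic fibre need not be smooth, and the proofs use neither resolution of singularities nor the minimal model program. The appendix extends the first result to pseudo-rational and canonical singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p>0$. The part of $H^i(X,\Osh_X)$ on which Frobenius is bijective is $H^i_{\text{\'et}}(X,\Fp)\otimes k$ \cite[Exp.~XXII]{SGA7}. We write $h^i(X)$ for its dimension, so that $h^i(X)=0$ if and only if Frobenius is nilpotent on $H^i(X,\Osh_X)$. This paper studies the vanishing of these numbers when $X$ has many rational curves.

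\subsection{General background}

In characteristic zero, a uniruled variety has $H^n(X,\Osh_X)=0$, and a rationally chain connected variety has $H^i(X,\Osh_X)=0$ for all $i>0$. Both statements fail in characteristic $p$, because the families of curves may be inseparable. For instance, the Fermat surface of degree $p^e+1$ is unirational \cite{Shi}. The natural replacements are the following two questions.
\begin{enumerate}
\item[(A)] If $X$ is uniruled, is $h^n(X)=0$?
\item[(B)] If $X$ is rationally chain connected, is $h^i(X)=0$ for all $i>0$?
\end{enumerate}

In degree one, (B) concerns the fundamental group. Nygaard proved that a unirational threefold has fundamental group of order prime to $p$ \cite{Nyg}. This was extended to all dimensions by Suwa \cite{Suw} and Ekedahl \cite{Eke}, cf.\ \cite{Cre}, and to rationally chain connected varieties by Chambert-Loir \cite{CL}. For varieties of Fano type of low dimension, mod $p$ vanishing is due to Baudin, Bernasconi and Kawakami \cite{BBK}.

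\subsection{Vanishing up to torsion}

Both questions are understood with rational coefficients. Esnault showed that a rationally chain connected variety has $H^i(X,W\Osh_X)_{\QQ}=0$ for $i>0$ \cite{Esn}. In particular $H^i_{\text{\'et}}(X,\QQ_p)=0$ for $i>0$, and $\sum_i(-1)^ih^i(X)=1$. Together with the result in degree one, this answers (B) for surfaces. Relative versions of Esnault's theorem were obtained by Chatzistamatiou and R\"ulling \cite{CR12}.

Patakfalvi and Zdanowicz showed that a uniruled variety has $H^n(X,W\Osh_X)_{\QQ}=0$, and they answered (A) when the canonical bundle is trivial \cite{PZ}, cf.\ \cite{Bau}. Patakfalvi gave a criterion for non-uniruledness with no condition on the canonical bundle \cite[Theorem 1.3]{Pat}. It requires an inequality between the cohomology groups in degrees $n$ and $n-1$.

The remaining difficulty is torsion. Pulling back to a family of rational curves shows only that a class is killed by the degree of the family, and this degree may be divisible by $p$.

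\subsection{Statement of results}

We answer (A) in every dimension.

\begin{theorem}\label{top}
Let $X$ and $Y$ be smooth projective varieties of dimension $n$ over $k$.

(i) If there is a dominant rational map $Y\dashrightarrow X$, separable or not, then $h^n(X)\leq h^n(Y)$.

(ii) If $X$ is uniruled, then $h^n(X)=0$.
\end{theorem}

Thus $X$ is never uniruled when Frobenius is bijective on $H^n(X,\Osh_X)\neq0$. The inequality in (i) does not come from pullback, which can be zero, cf.\ Example \ref{enriques}. As a consequence, we answer (B) for threefolds.

\begin{theorem}\label{threefold}
Let $X$ be a smooth projective rationally chain connected variety of dimension at most $3$ over $k$. Let $R$ be $\ZZ/p^m\ZZ$, $m\geq1$, or $\ZZ_p$. Then $H^i_{\text{\rm\'et}}(X,R)=0$ for all $i>0$. In particular, Frobenius is nilpotent on $H^i(X,\Osh_X)$ for all $i>0$.
\end{theorem}

For the relative version, call a finitely generated field extension $L/E$ \emph{rationally connected} if $L\otimes_EE^{\sep}$ is a field and $(L\otimes_E\overline E)_{\rm red}$ is the function field of a rationally connected variety over $\overline E$. In transcendence degree zero, these are the finite purely inseparable extensions.

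\begin{theorem}\label{relative}
Let $f:X\to Y$ be a surjective projective morphism of smooth varieties over $k$. Suppose that $k(X)/k(Y)$ is rationally connected of transcendence degree at most $3$. Then for all $m\geq1$,
\[
R^if_*\ZZ/p^m\ZZ=\begin{cases}\ZZ/p^m\ZZ,&i=0,\\0,&i>0.\end{cases}
\]
\end{theorem}

Here $f$ need not be flat or separable. In particular, every geometric fibre of $f$, of whatever dimension, has the mod $p$ cohomology of a point. The same methods answer (B) for a class of varieties of arbitrary dimension.

\begin{corollary}\label{towers}
Let $X$ be a smooth projective variety over $k$. Suppose there are finitely generated extensions $k=L_0,L_1,\ldots,L_r=k(X)$ of $k$ such that for each $j$ one of the following holds.

(i) One of $L_{j-1}$, $L_j$ is a rationally connected extension of the other, of transcendence degree at most $3$.

(ii) $L_j$ is the fixed field of a finite group of $k$-automorphisms of $L_{j-1}$.

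\noindent Then $h^i(X)=0$ for all $i>0$.
\end{corollary}

This applies, for example, to every smooth projective model of a finite quotient of a purely inseparably unirational variety. We do not settle (B) in general in dimension at least four. For a rationally chain connected fourfold, the results above give $h^1=h^4=0$ and $h^2=h^3$.

\medskip

The proofs work with the limit of the cohomology of all projective models of a function field, in the manner of Zariski's Riemann surface. These groups are close to H\"ubner's tame cohomology, for which purity and homotopy invariance are proved in \cite{Hub} assuming resolution of singularities. We show that they do not change under $\PP^1$-fibrations, and that they can be computed on a smooth model. For two smooth models, the agreement of the cohomology groups already follows from \cite[Theorem 3.2.8]{CR11}.

The main new step concerns a finite extension of function fields. We stratify a model by the power of $p$ that divides all local degrees, and we divide the trace by this power on each stratum. The resulting map of sheaves is surjective, so it is surjective on cohomology in the top degree. This works over an arbitrary strictly henselian valuation ring, which is what Theorem \ref{relative} requires.

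\subsection{Structure of the paper}

Section \ref{models} introduces models and their cohomology. Section \ref{fibrations} reduces statements on fibrations to statements over valuation rings, and treats the projective line and smooth varieties. Theorem \ref{top} is proved in Section \ref{topdegree}. Section \ref{mainsection} contains the proofs of Theorems \ref{threefold} and \ref{relative}, and Section \ref{quotients} that of Corollary \ref{towers}. Singular varieties are considered in Appendix \ref{appendix}.

\section{Models of function fields}\label{models}

In this section we fix conventions, state the standard results that we use, and define the cohomology of a function field.

\subsection{Notations}

All schemes are $\Fp$-schemes. Cohomology is \'etale cohomology unless the coefficients are coherent, and $\Lambda=\ZZ/p^m\ZZ$ for some $m\geq1$. Varieties are integral.

Let $X$ be a projective variety of dimension $n$ over an algebraically closed field. It is \emph{uniruled} if there is a dominant rational map $S\times\PP^1\dashrightarrow X$, where $S$ is a variety of dimension $n-1$. It is \emph{rationally connected} if there are a variety $M$ and a morphism $u:M\times\PP^1\to X$ such that
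\[
(u_0,u_\infty):M\longrightarrow X\times X,\qquad s\longmapsto (u(s,0),u(s,\infty)),
\]
is dominant. Both properties are birational. It is \emph{rationally chain connected} if, over every algebraically closed extension of the ground field, any two points are joined by a chain of rational curves. For $n\geq1$, each of the last two properties implies the first \cite[IV.3.3]{Kol}.

We use the following facts.
\begin{enumerate}
\item[(F1)] If $Z$ is proper over a separably closed field, then $H^i(Z,\mathcal F)=0$ for $i>\dim Z$ and every sheaf $\mathcal F$ of $\Lambda$-modules \cite[X, 5.2]{SGA4}.
\item[(F2)] For $f$ proper, the higher direct images of torsion sheaves commute with base change. In particular, a proper scheme over a strictly henselian local ring has the same torsion cohomology as its closed fibre. If $f$ is also of finite presentation, then $R^if_*\Lambda$ is constructible \cite[XII, 5.1 and XIV, 1.1]{SGA4}.
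\item[(F3)] For $f:Z'\to Z$ finite locally free, there is a trace $\Tr:f_*\ZZ\to\ZZ$. On the stalk at an algebraically closed point $z$, it is $(c_y)\mapsto\sum_yd_yc_y$, where $y$ runs over $f^{-1}(z)$ and $d_y$ is the length of the fibre at $y$ \cite[XVII, 6.2.3]{SGA4}.
\item[(F4)] Let $Z'\to Z$ be a dominant morphism of finite type between quasi-compact separated integral schemes. After blowing up a nonzero ideal of finite type on $Z$, the strict transform of $Z'$ becomes flat and of finite presentation \cite[I, 5.2.2]{RG}.
\item[(F5)] An integral scheme that is dominant and of finite type over a valuation ring is flat and of finite presentation \cite[I, 3.4.7]{RG}. Its nonempty fibres all have the same dimension \cite[Tag 0B2J]{Sta}.
\end{enumerate}

Note that a scheme is integral if it is flat over an integral scheme and has integral generic fibre. By base change to valuation rings, (F5) then implies the following.
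\begin{enumerate}
\item[(F6)] A proper flat morphism of finite presentation between integral schemes, which is generically finite of degree $d$, is finite locally free of degree $d$.
\end{enumerate}

\subsection{Basic constructions}

A \emph{base ring} $A$ is a noetherian domain or a valuation ring. Fields count as valuation rings. A \emph{function field over $A$} is a finitely generated extension of the fraction field of $A$, and its transcendence degree is taken over that fraction field.

\begin{dfn}
A \emph{model} of a function field $L$ over $A$ is an integral projective $A$-scheme whose function field is identified with $L$ over $A$. Any two models are dominated by a third. We set
\[
H^i(L/A,\Lambda):=\varinjlim_{\X}H^i(\X,\Lambda),
\]
where $\X$ runs over the models of $L$. We say that $L$ is \emph{acyclic over $A$} if $H^i(L/A,\Fp)=0$ for all $i>0$.
\end{dfn}

If $L$ is acyclic, then $H^i(L/A,\Lambda)=0$ for $i>0$, by induction on $m$. Let $\mathcal Z$ be a projective $A$-scheme. A point $z\in\mathcal Z(L)$ extends to a morphism from some model of $L$, so it defines a map
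\[
z^*:H^i(\mathcal Z,\Lambda)\longrightarrow H^i(L/A,\Lambda).
\]
In particular, an inclusion $L\subseteq L'$ induces a restriction map $H^i(L/A,\Lambda)\to H^i(L'/A,\Lambda)$.

\begin{dfn}
A \emph{flat pair} for $L\subseteq L'$ is a flat morphism $f:\X'\to\X$, from a model of $L'$ to a model of $L$, which induces the given inclusion.
\end{dfn}

Flat pairs are of finite presentation by (F5). By (F4), any model of $L$ and any model of $L'$ are simultaneously dominated by a flat pair. Hence both limits may be taken over the filtered set of flat pairs.

\begin{lemma}\label{basic}
(i) If $[L':L]=d$ is finite, then $d$ kills the kernel of the map $H^i(L/A,\Lambda)\to H^i(L'/A,\Lambda)$.

(ii) Let $V$ be a strictly henselian valuation ring, and let $\X$ be a model of a function field of transcendence degree $n$ over $V$. Then $H^i(\X,\mathcal F)=0$ for $i>n$ and every sheaf $\mathcal F$ of $\Lambda$-modules.
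\end{lemma}

\begin{proof}
A class in the kernel is represented by a class $\alpha$ with $f^*\alpha=0$, for some flat pair $f$. By (F6) and (F3), $d\alpha=\Tr f^*\alpha=0$. Part (ii) follows from (F2), (F5) and (F1).
\end{proof}

\subsection{\'Etale base change}

Let $A$ be a normal local base ring with fraction field $K$. Its strict henselization $A^{\sh}$ is again a base ring, cf.\ \cite[Tag 0ASK]{Sta} for valuation rings. We denote the fraction field of $A^{\sh}$ by $K^{\sh}$. It is separable algebraic over $K$.

\begin{lemma}\label{cofinal}
Let $L$ be a function field over a base ring $A$.

(i) Let $\X$ be a model of $L$, and let $\X'\to\X$ be finite \'etale with $\X'$ integral. As $\X_1$ runs over the models dominating $\X$, the schemes $\X'\times_{\X}\X_1$ are cofinal among the models of the function field of $\X'$.

(ii) Suppose that $A$ is normal and local, and that $L^{\sh}:=L\otimes_KK^{\sh}$ is a field. As $\X$ runs over the models of $L$, the schemes $\X\otimes_AA^{\sh}$ are cofinal among the models of $L^{\sh}$ over $A^{\sh}$.
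\end{lemma}

\begin{proof}
Let $\U\to\X$ be affine and \'etale with $\U$ integral, and let $\phi:\U\dashrightarrow\PP^r_A$ be a rational map. We claim that $\phi$ extends to $\U_1:=\U\times_{\X}\X_1$ for some model $\X_1$ dominating $\X$.

Let $\Gamma$ be the closure of the graph of $\phi$. By (F4), we may choose $\X_1$ such that the strict transform $\Gamma_1$ is flat and of finite presentation over $\X_1$. The scheme $\U_1$ is integral and \'etale over $\X_1$. Thus the proper birational morphism $\Gamma_1\to\U_1$ is flat and of finite presentation. It is an isomorphism by (F6), which proves the claim.

Every model of a field is the closure of a point of some $\PP^r$ with values in that field. So the claim with $\U=\X'$ gives (i). For (ii), the schemes $\X\otimes_AA^{\sh}$ are integral, being flat over $\X$ with generic fibre $\Spec L^{\sh}$. Since $A$ is normal, $A^{\sh}$ is a filtered union of \'etale $A$-algebras $B$ that are domains. A point of $\PP^r(L^{\sh})$ is defined over the field $L\otimes_AB$ for some $B$, and we apply the claim to $\U=\X\otimes_AB$.
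\end{proof}

\section{Fibrations and the projective line}\label{fibrations}

\subsection{The fibration step}

We first show that the cohomology of a fibration can be controlled one valuation at a time.

\begin{proposition}\label{fibration}
Let $E\subseteq L$ be function fields over a base ring $A$, such that $L\otimes_EE^{\sep}$ is a field. Suppose that for every valuation ring $W$ of $E$ containing $A$, the field $L\otimes_EE^{\sh}$ is acyclic over $W^{\sh}$, where $E^{\sh}$ is the fraction field of $W^{\sh}$. Then for all $i\geq0$,
\[
H^i(E/A,\Lambda)\overset{\sim}{\longrightarrow}H^i(L/A,\Lambda).
\]
\end{proposition}

\begin{proof}
Let $f_\lambda:\X_\lambda\to\Y_\lambda$ run over the flat pairs for $E\subseteq L$. For $W$ as above, the schemes $\X_\lambda\times_{\Y_\lambda}\Spec W$ are models of $L$ over $W$. They are cofinal, because every point of $\PP^r(L)$ extends to some $\X_\lambda$. By Lemma \ref{cofinal} (ii), their base changes to $W^{\sh}$ are integral, and
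\begin{equation}\label{stalks}
\varinjlim_\lambda H^i\big(\X_\lambda\times_{\Y_\lambda}\Spec W^{\sh},\Lambda\big)=0\qquad\text{for }i>0.
\end{equation}
By (F2), the term of index $\lambda$ is the stalk of $R^if_{\lambda*}\Lambda$ at the centre of $W$. Every point of $\Y_\lambda$ is the centre of some $W$, so $f_{\lambda*}\Lambda=\Lambda$.

Fix $\lambda$ and $i>0$. For a pair $\mu$ dominating $\lambda$, write $\pi:\Y_\mu\to\Y_\lambda$. Let $B_\mu\subseteq\Y_\mu$ be the set of points at which the map
\[
\pi^*R^if_{\lambda*}\Lambda\longrightarrow R^if_{\mu*}\Lambda
\]
is nonzero. The sets $B_\mu$ form an inverse system. They are constructible by (F2), hence compact in the constructible topology.

Suppose that they are all nonempty. Then there is a compatible family of points $y_\mu\in B_\mu$. Each element of $E$ defines a morphism from some $\Y_\mu$ to $\PP^1_A$. Hence the union $W$ of the local rings $\Osh_{\Y_\mu,y_\mu}$ is a valuation ring of $E$, with centres $y_\mu$. The term of index $\lambda$ in (\ref{stalks}) is finite, so it maps to zero in the term of some index $\mu$. This contradicts $y_\mu\in B_\mu$.

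Therefore some $B_\mu$ is empty. It follows that $\varinjlim_\lambda H^j(\Y_\lambda,R^if_{\lambda*}\Lambda)=0$ for all $j$ and all $i>0$. We conclude by taking the limit of the Leray spectral sequences.
\end{proof}

\subsection{The base case}

If a $\ZZ/p\ZZ$-torsor on a model of $L$ has a section over the generic point, then the closure of this section is a model on which the torsor becomes trivial. Hence its class in $H^1(L/A,\Fp)$ is zero. Recall also that for any field $T$, every finite \'etale cover of $\PP^1_T$ is pulled back from $\Spec T$.

\begin{lemma}\label{line}
Let $V$ be a strictly henselian valuation ring with fraction field $K$. Then $K(t)$ is acyclic over $V$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic} (ii), only $H^1$ needs to be considered. Take a $\ZZ/p\ZZ$-torsor on a model $\X$. We may assume that $\X$ dominates $\PP^1_V$, so that $\X_K=\PP^1_K$. The point $0\in\X(K)$ extends to a $V$-point, over which the torsor is trivial. Thus the torsor is trivial on $\PP^1_K$, and its class vanishes in the limit.
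\end{proof}

\begin{corollary}\label{homotopy}
Let $E$ be a function field over a base ring $A$.

(i) The map $H^i(E/A,\Lambda)\to H^i(E(t)/A,\Lambda)$ is an isomorphism for all $i$.

(ii) Let $\mathcal Z$ be a projective $A$-scheme and $\gamma:\PP^1_E\to\mathcal Z$ an $A$-morphism. Then $\gamma(0)^*=\gamma(\infty)^*$ as maps $H^i(\mathcal Z,\Lambda)\to H^i(E/A,\Lambda)$.
\end{corollary}

\begin{proof}
Part (i) follows from Proposition \ref{fibration} and Lemma \ref{line}. For (ii), let $\alpha\in H^i(\mathcal Z,\Lambda)$. By (i), we can choose a model $\Y$ of $E$, a class $\beta\in H^i(\Y,\Lambda)$, and a model $\mathcal C$ of $E(t)$ dominating $\PP^1_{\Y}$, such that $\gamma$ extends to $\mathcal C$ and the pullbacks of $\alpha$ and $\beta$ to $\mathcal C$ agree. The generic fibre of $\mathcal C\to\Y$ is $\PP^1_E$, so $0$ and $\infty$ are points of $\mathcal C(E)$. Pulling back along them gives $\gamma(0)^*\alpha=\beta=\gamma(\infty)^*\alpha$ in $H^i(E/A,\Lambda)$.
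\end{proof}

\subsection{Smooth models}

We call a ring \emph{smooth strictly local} if it is the strict henselization of a local ring of a smooth variety over some field.

\begin{proposition}\label{smooth}
(i) The fraction field of a smooth strictly local ring $R$ is acyclic over $R$.

(ii) Let $X$ be a model of $L$ over a noetherian base ring $A$. Suppose that all the rings $\Osh_{X,x}^{\sh}$ are smooth strictly local. Then $H^i(X,\Lambda)\to H^i(L/A,\Lambda)$ is an isomorphism for all $i$.
\end{proposition}

\begin{proof}
For a normal model $X$ over a noetherian base ring, set $\mathcal R^i:=\varinjlim_\pi R^i\pi_*\Lambda$, where $\pi:X'\to X$ runs over the models dominating $X$. We have $\mathcal R^0=\Lambda$ by Zariski's main theorem, and there is a spectral sequence
\begin{equation}\label{leray}
E_2^{j,i}=H^j(X,\mathcal R^i)\Longrightarrow H^{i+j}(L/A,\Lambda).
\end{equation}
The localizations of the $X'$ at $x\in X$ are cofinal among the models of $L$ over $\Osh_{X,x}$. By Lemma \ref{cofinal} (ii), the stalk of $\mathcal R^i$ at $x$ is therefore $H^i(\operatorname{Frac}(R)/R,\Lambda)$ with $R=\Osh^{\sh}_{X,x}$. Thus (i) implies (ii).

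We prove (i) by induction on the dimension $n$ of the smooth variety, for all ground fields $k_0$ at once. The case $n=0$ is clear. Using \'etale coordinates, we may assume that the variety is $X=\PP^n_{k_0}$. We may also assume that $k_0$ is separably closed. We must show that $\mathcal R^i=0$ for $i>0$.

At a non-closed point of $\mathbb A^n_{k_0}$, one of the coordinates, say $t_1$, has transcendental image in the residue field. The local ring is then a local ring of $\mathbb A^{n-1}_{k_0(t_1)}$. By induction, $\mathcal R^i$ has zero stalks at all non-closed points. So each constructible subsheaf of $\mathcal R^i$ is a finite sum of skyscraper sheaves at closed points, and $\mathcal R^i$ is the union of these subsheaves. Hence $\mathcal R^i$ has no higher cohomology, and it vanishes if it has no global sections.

The Artin--Schreier sequence gives $H^j(\PP^n_{k_0},\Lambda)=0$ for $j>0$. Thus (\ref{leray}) yields
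\[
H^0(X,\mathcal R^i)=H^i\big(k_0(t_1,\ldots,t_n)/k_0,\Lambda\big),
\]
and this group is zero by Corollary \ref{homotopy} (i).
\end{proof}

\section{Cohomology in the top degree}\label{topdegree}

In this section and the next, $V$ is a strictly henselian valuation ring with fraction field $K$. The case $V=K=k$ is allowed.

\subsection{The divided trace}

\begin{proposition}\label{divided}
Let $L\subseteq L'$ be a finite extension of function fields of transcendence degree $n$ over $V$. Then
\[
\dim_{\Fp}H^n(L/V,\Fp)\leq\dim_{\Fp}H^n(L'/V,\Fp).
\]
\end{proposition}

\begin{proof}
Let $d=[L':L]$ and $c=v_p(d)$. Let $f:\X'\to\X$ be a flat pair, which is finite locally free of degree $d$ by (F6). For $x\in\X$, set
\[
e(x):=\min_y v_p(d_y),
\]
where $y$ runs over a geometric fibre at $x$ and $d_y$ is as in (F3). Since $\sum_yd_y=d$, we have $0\leq e(x)\leq c$.

The set $U_a:=\{x\mid e(x)\leq a\}$ consists of the points where the image of $\Tr$ in the constant sheaf $\ZZ/p^{a+1}\ZZ$ has nonzero stalk. Hence it is open. Let $\mathcal F_a\subseteq\Fp$ be the extension by zero of the constant sheaf on $U_a$. We obtain a filtration
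\[
0=\mathcal F_{-1}\subseteq\mathcal F_0\subseteq\cdots\subseteq\mathcal F_c=\Fp.
\]
The quotient $\mathcal G_a:=\mathcal F_a/\mathcal F_{a-1}$ is a subsheaf of the constant sheaf on the closed set $\X\setminus U_{a-1}$. Its stalk is $\Fp$ where $e=a$, and zero elsewhere.

On $\X\setminus U_{a-1}$, the trace takes values in $p^a\ZZ$. The reduction of $p^{-a}\Tr$ mod $p$ vanishes where $e>a$, so it defines a map
\[
\tau_a:f_*\Fp\longrightarrow\mathcal G_a.
\]
At a point with $e=a$, this map is $(c_y)\mapsto\sum_yp^{-a}d_yc_y$, which is surjective. At each point, exactly one of the sheaves $\mathcal G_a$ has nonzero stalk. Hence $(\tau_a)_a:f_*\Fp\to\bigoplus_a\mathcal G_a$ is surjective. By Lemma \ref{basic} (ii), its kernel has no $H^{n+1}$. We get a surjection
\begin{equation}\label{surjection}
H^n(\X',\Fp)\longrightarrow\bigoplus_{a=0}^cH^n(\X,\mathcal G_a).
\end{equation}

Next, let $f_1:\X_1'\to\X_1$ be a flat pair dominating $f$, with $\pi:\X_1\to\X$. We mark the corresponding objects with an index $1$. The composite
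\[
\pi^*f_*\ZZ\longrightarrow f_{1*}\ZZ\xrightarrow{\ \Tr_1\ }\ZZ
\]
agrees with $\pi^*\Tr$ at the generic point. Since the target is constant and $\X_1$ is integral, the two maps agree everywhere. In particular $e_1\leq e\circ\pi$. Thus $\pi^*\mathcal F_a\subseteq\mathcal F_{a,1}$, and we get transition maps $\pi^*\mathcal G_a\to\mathcal G_{a,1}$.

We claim that these commute with $\tau_a$ and $\tau_{a,1}$. It suffices to check this at a point $x$ with $e_1(x)=a$. If $e(\pi(x))=a$, both composites equal $p^{-a}\pi^*\Tr$ mod $p$. If $e(\pi(x))>a$, both are zero.

So we may pass to the limit in (\ref{surjection}). We find that $H^n(L'/V,\Fp)$ surjects onto $\bigoplus_aG_a$, where $G_a:=\varinjlim H^n(\X,\mathcal G_a)$. On the other hand, the sheaves $\mathcal F_a$ induce a finite filtration of $H^n(L/V,\Fp)$, whose $a$-th graded piece is a subquotient of $G_a$. The inequality follows.
\end{proof}

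\subsection{Uniruled varieties}

We call a function field $L$ of transcendence degree $n$ over $V$ \emph{uniruled} if it embeds over $K$ into $E(t)$, for some function field $E$ of transcendence degree $n-1$.

\begin{corollary}\label{uniruled}
If $L$ is uniruled of transcendence degree $n$, then $H^n(L/V,\Fp)=0$.
\end{corollary}

\begin{proof}
By Corollary \ref{homotopy} (i) and Lemma \ref{basic} (ii), we have $H^n(E(t)/V,\Fp)=H^n(E/V,\Fp)=0$. Now apply Proposition \ref{divided} to the finite extension $L\subseteq E(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
By Proposition \ref{smooth} (ii), $H^n(X,\Fp)=H^n(k(X)/k,\Fp)$, and likewise for $Y$. So (i) and (ii) are the case $V=k$ of Proposition \ref{divided} and Corollary \ref{uniruled}.
\end{proof}

\begin{example}\label{enriques}
Let $p=2$, and let $X$ be an Enriques surface whose universal cover is an \'etale double cover $Y\to X$. Then $h^1(X)=h^2(X)=1$, and $H^2(X,\mathbb F_2)$ is spanned by the Bockstein of the class of the cover. The pullback to $H^2(Y,\mathbb F_2)$ is therefore zero. Moreover, $H^i(X,\QQ_2)=0$ for $i>0$, so vanishing with rational coefficients does not by itself give Theorem \ref{top} or \ref{threefold}.
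\end{example}

\section{Rationally connected varieties}\label{mainsection}

\subsection{The mod $p^m$ and $\ZZ_p$ \'etale cohomology of threefolds}

\begin{lemma}\label{bockstein}
Let $L$ be a function field over $V$ with $H^1(L/V,\Fp)=H^3(L/V,\Fp)=0$. Suppose that one nonzero integer kills $H^2(L/V,\ZZ/p^m\ZZ)$ for all $m$. Then $H^2(L/V,\Fp)=0$.
\end{lemma}

\begin{proof}
Set $D^i:=\varinjlim_mH^i(L/V,p^{-m}\ZZ/\ZZ)$. Multiplication by $p$ on $\QQ_p/\ZZ_p$ gives exact sequences
\[
0\longrightarrow D^{i-1}/pD^{i-1}\longrightarrow H^i(L/V,\Fp)\longrightarrow D^i[p]\longrightarrow0.
\]
The case $i=1$ shows that the $p$-primary group $D^1$ is zero. The case $i=3$ shows that $D^2$ is $p$-divisible. As it is killed by a power of $p$, it is zero. The case $i=2$ now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefold}]
Let $L=k(X)$, so that $H^i(X,\Lambda)=H^i(L/k,\Lambda)$ by Proposition \ref{smooth}. Over some finite extension $T$ of $L$, the generic point of $X$ is joined to a $k$-point by a chain of morphisms $\PP^1_T\to X$. By Corollary \ref{homotopy} (ii), the map $H^i(X,\Lambda)\to H^i(T/k,\Lambda)$ is zero for $i>0$. Lemma \ref{basic} (i) shows that $[T:L]$ kills $H^i(L/k,\Lambda)$ for all $m$ and all $i>0$.

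The fundamental group of $X$ is finite of order prime to $p$ \cite{CL}, so $h^1(X)=0$. By Theorem \ref{top} and (F1), $h^i(X)=0$ for $i\geq3$. Lemma \ref{bockstein} gives $h^2(X)=0$. The statement for $\ZZ/p^m\ZZ$ follows by induction on $m$, and the one for $\ZZ_p$ by passing to the inverse limit.
\end{proof}

\subsection{Curves defined over extensions of bounded degree}

For Theorem \ref{relative}, we need the same argument over $V$ and with no smooth model. We first make the degree of $T$ independent of the model.

\begin{dfn}
Let $N\geq1$. A function field $L$ over $V$ has \emph{property $(P_N)$} if, for every $K$-variety $U$ with function field $L$, there are an extension $T/L$ of degree at most $N$ and a rational map $\gamma:\PP^1_T\dashrightarrow U$ over $K$ such that:

(i) $\gamma$ is defined at $0$, and the image of $\gamma(0)$ is a closed point of $U$;

(ii) $\gamma$ is defined at $\infty$, and $\gamma(\infty)$ is the point $\Spec T\to\Spec L\to U$.
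\end{dfn}

\begin{lemma}\label{paths}
Let $L/K$ be rationally connected of transcendence degree $n\geq1$. Then $L$ is uniruled and has property $(P_N)$ for some $N$.
\end{lemma}

\begin{proof}
We descend the data in the definition of rational connectedness from $\overline K$ to a finite extension $K_1$ of $K$. This gives a geometrically integral projective $K_1$-variety $X_1$, whose function field $L_1$ is finite over $L$, and a morphism $u:M\times\PP^1\to X_1$ with $(u_0,u_\infty)$ dominant. After enlarging $K_1$, a uniruling of $X_1$ is also defined over $K_1$. Hence $L$ is uniruled.

Replace $M$ by the closure of a closed point of the generic fibre of $(u_0,u_\infty)$, and then shrink it. We may thus assume that $M$ is finite locally free, of some degree $d$, over a dense open subset $\Omega\subseteq X_1\times_{K_1}X_1$. Choose a finite surjection $X_1\to\PP^n_{K_1}$, and let $\delta$ be its degree. The field $K_1$ is infinite, since $V$ is strictly henselian. Taking preimages of rational points in the flat locus, we see that the closed points of degree at most $\delta$ are dense in $X_1$.

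Given $U$, choose a dense open subset $U_1\subseteq X_1$ with a morphism $U_1\to U$ inducing $L\subseteq L_1$. Choose a closed point $x_0\in U_1\cap\mathrm{pr}_1(\Omega)$ of degree at most $\delta$. The scheme $x_0\times_{K_1}X_1$ is integral, and its generic point lies in $\Omega$. Let $s\in M$ lie over this generic point, and let $T$ be its residue field. Then $[T:L]\leq N:=d\,\delta\,[L_1:L]$. The composite of $u_s:\PP^1_T\to X_1$ with $U_1\to U$ is the required map $\gamma$.
\end{proof}

The next lemma is a form of the argument of Bloch and Srinivas \cite{BS}.

\begin{lemma}\label{torsion}
If $L$ has property $(P_N)$, then $N!$ kills $H^i(L/V,\Lambda)$ for all $m$ and all $i>0$.
\end{lemma}

\begin{proof}
Let $\alpha\in H^i(\X,\Lambda)$ for a model $\X$. Choose $T$ and $\gamma$ for $U=\X_K$. As $\X_K$ is projective, $\gamma$ is a morphism. By Corollary \ref{homotopy} (ii), the restriction of $\alpha$ to $H^i(T/V,\Lambda)$ is $\gamma(0)^*\alpha$. This class comes from $H^i(K(x_0)/V,\Lambda)$, where $x_0$ is the image of $\gamma(0)$. That group is zero by Lemma \ref{basic} (ii), and we conclude by Lemma \ref{basic} (i).
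\end{proof}

\subsection{Unramified extensions}

We call a finite field extension $L'/L$ \emph{unramified} if it is the generic fibre of a finite \'etale cover $\X'\to\X$ of some model of $L$. By Lemma \ref{cofinal} (i), a tower of two unramified extensions is unramified. The degree bound below follows the usual proof that the fundamental group of a rationally connected variety is finite, cf.\ \cite{CL}.

\begin{lemma}\label{unramified}
Suppose that $L$ is uniruled and has property $(P_N)$, and let $L'/L$ be unramified. Then $[L':L]\leq N$, and $L'$ is uniruled and has property $(P_N)$.
\end{lemma}

\begin{proof}
Let $\X'\to\X$ be as above. An embedding $L\subseteq E(t)$ gives a morphism $\PP^1_E\to\X$. The pullback of $\X'$ splits over $\PP^1_{E'}$ for some finite extension $E'/E$. Hence $L'$ embeds into $E'(t)$, and it is uniruled.

Let $U'$ be a $K$-variety with function field $L'$. Choose a dense open subset $U\subseteq\X_K$ whose preimage in $\X'_K$ is identified with an open subset of $U'$. Take $T$ and $\gamma$ for $U$, extend $\gamma$ to a morphism $\PP^1_T\to\X$, and let $x_0$ be the image of $\gamma(0)$.

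The closure of $x_0$ in $\X$ is integral and finite over $V$, so it is the spectrum of a strictly henselian local ring. Thus $\X'\to\X$ splits over $x_0$, and its pullback to $\PP^1_T$ splits. Let $\gamma':\PP^1_T\to\X'$ be a lift of $\gamma$. The point $\gamma'(\infty)$ is an $L$-embedding $L'\to T$, so $[L':L]\leq N$ and $[T:L']\leq N$. The image of $\gamma'(0)$ lies over $x_0$, so it is a closed point of $U'$.
\end{proof}

\subsection{The main theorem for fibrations}

\begin{theorem}\label{valuative}
Let $V$ be a strictly henselian valuation ring of characteristic $p$ with fraction field $K$. Let $L/K$ be rationally connected of transcendence degree $n\leq3$. Then $L$ is acyclic over $V$.
\end{theorem}

\begin{proof}
The case $n=0$ follows from Lemma \ref{basic} (ii), so let $n\geq1$. By Lemmas \ref{paths} and \ref{unramified}, there is an $N$ such that every unramified extension $L'/L$ has degree at most $N$, is uniruled, and has property $(P_N)$. We show that each such $L'$ is acyclic, by descending induction on $[L':L]$.

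Suppose that $H^1(L'/V,\Fp)\neq0$. A nonzero class is represented by a $\ZZ/p\ZZ$-torsor on a model, which has no section over the generic point. Its generic fibre is therefore an unramified cyclic extension $L''/L'$ of degree $p$. By induction, $L''$ is acyclic. By Lemma \ref{cofinal} (i), the Hochschild--Serre spectral sequences give in the limit
\[
H^a\big(\ZZ/p\ZZ,H^b(L''/V,\Fp)\big)\Longrightarrow H^{a+b}(L'/V,\Fp).
\]
Hence $H^a(L'/V,\Fp)=H^a(\ZZ/p\ZZ,\Fp)\neq0$ for all $a\geq0$. This contradicts Lemma \ref{basic} (ii).

Thus $H^1(L'/V,\Fp)=0$. Since $n\leq3$, Corollary \ref{uniruled} and Lemma \ref{basic} (ii) give $H^i(L'/V,\Fp)=0$ for $i\geq3$. Finally, $H^2(L'/V,\Fp)=0$ by Lemmas \ref{torsion} and \ref{bockstein}.
\end{proof}

\begin{corollary}\label{fields}
Let $E\subseteq L$ be function fields over a base ring $A$. If $L/E$ is rationally connected of transcendence degree at most $3$, then $H^i(E/A,\Lambda)\to H^i(L/A,\Lambda)$ is an isomorphism for all $i$.
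\end{corollary}

\begin{proof}
For every separable algebraic extension $E'/E$, the extension $(L\otimes_EE')/E'$ is rationally connected. So Theorem \ref{valuative} verifies the hypothesis of Proposition \ref{fibration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
Let $y\in Y$, let $R=\Osh^{\sh}_{Y,y}$, and let $E$ be the fraction field of $R$. The scheme $X_R:=X\times_Y\Spec R$ is a model over $R$ of the field $L=k(X)\otimes_{k(Y)}E$. Its strict local rings are strict local rings of $X$. By Proposition \ref{smooth} (ii) and Corollary \ref{fields}, the stalk of $R^if_*\Lambda$ at $y$ is
\[
H^i(X_R,\Lambda)\cong H^i(L/R,\Lambda)\cong H^i(E/R,\Lambda).
\]
The last group is $\Lambda$ for $i=0$. It is zero for $i>0$ by Proposition \ref{smooth} (i).
\end{proof}

\section{Finite quotients}\label{quotients}

We now work over $k$. The following argument is the classical one from Smith theory \cite[Chapter III]{Bre}, applied to the system of all models.

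\begin{proposition}\label{smith}
Let $L$ be acyclic over $k$, and let $G$ be a finite group of $k$-automorphisms of $L$. Then $L^G$ is acyclic over $k$.
\end{proposition}

\begin{proof}
By Lemma \ref{basic} (i), we may replace $G$ by a Sylow $p$-subgroup. By induction along a normal series, we may then assume that $G$ is generated by an element $g$ of order $p$. The $G$-stable models $X$ are cofinal among the models of $L$. Their quotients $X/G$ are cofinal among the models of $L^G$.

Let $q:X\to X/G$ be the quotient map, and set $\mathcal M:=q_*\Fp$. Let $\Phi\subseteq X/G$ be the image of the fixed locus, and let $\mathcal N$ be the direct image of the constant sheaf $\Fp$ on $\Phi$. The stalks of $\mathcal M$ are $\Fp[G]$ outside $\Phi$, and the trivial module $\Fp$ on $\Phi$. With $\sigma=1-g$ and $\rho=\sigma^{p-1}$, we obtain exact sequences
\begin{gather*}
0\to\rho\mathcal M\to\mathcal M\to\sigma\mathcal M\oplus\mathcal N\to0,\qquad
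0\to\sigma\mathcal M\to\mathcal M\to\rho\mathcal M\oplus\mathcal N\to0,\\
0\to\rho\mathcal M\to\Fp\to\mathcal N\to0.
\end{gather*}
They are compatible with equivariant morphisms of models. Write $H^i(-)$ for the limit of the cohomology groups over the schemes $X/G$. Since $H^i(\mathcal M)=0$ for $i>0$, we have for all $i>0$
\[
H^i(\sigma\mathcal M)\oplus H^i(\mathcal N)\cong H^{i+1}(\rho\mathcal M),\qquad
H^i(\rho\mathcal M)\oplus H^i(\mathcal N)\cong H^{i+1}(\sigma\mathcal M).
\]
All these groups vanish for large $i$ by (F1). By descending induction, they vanish for all $i>0$. The third sequence now gives $H^i(L^G/k,\Fp)=0$ for $i>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{towers}]
The field $k$ is acyclic over itself. By Corollary \ref{fields} and Proposition \ref{smith}, so is each $L_j$. Now apply Proposition \ref{smooth} (ii) to $X$.
\end{proof}

\appendix
\section{Pseudo-rational and canonical singularities}\label{appendix}

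Theorem \ref{top} (ii) fails for a nodal cubic curve, so some condition on the singularities is needed. We consider normal projective varieties $X$ over $k$ with the following property:
\begin{equation}\label{forms}
\pi_*\omega_{X'}=\omega_X\quad\text{for every normal model }\pi:X'\to X.
\end{equation}
This is part of the definition of pseudo-rational singularities. It also holds when $X$ has canonical singularities.

\begin{proposition}\label{singular}
Let $X$ be a normal projective variety of dimension $n$ satisfying (\ref{forms}). If $X$ is uniruled, then Frobenius is nilpotent on $H^n(X,\Osh_X)$.
\end{proposition}

\begin{proof}
The map $H^n(X,\Osh_X)\to H^n(X',\Osh_{X'})$ is dual to the trace $H^0(X',\omega_{X'})\to H^0(X,\omega_X)$. So it is bijective for every normal model $X'$ dominating $X$, and these models are cofinal. Taking fixed points of Frobenius gives $H^n(X,\Fp)=H^n(k(X)/k,\Fp)$. This group is zero by Corollary \ref{uniruled}.
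\end{proof}

\begin{corollary}
A Frobenius split projective variety with canonical singularities and $\omega_X\cong\Osh_X$ is not uniruled.
\end{corollary}

\begin{proof}
The space $H^n(X,\Osh_X)$ is nonzero, and the splitting makes Frobenius injective on it.
\end{proof}

\begin{remark}
The singular version of the theorem of Patakfalvi and Zdanowicz \cite{PZ} is stated for $W\Osh$-rational singularities. Proposition \ref{singular} imposes no condition on higher direct images.
\end{remark}

\end{document}
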